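\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}

\title{Super-exponentially close cylinders in parameterised families: necessary and sufficient conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

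\begin{document}
\maketitle

\begin{abstract}
Baker showed that certain families of iterated function systems, built from two independent subfamilies, have members without exact overlaps whose cylinders approach one another at any prescribed speed. We replace his hypotheses by a condition that is necessary and sufficient for every continuous family on $\R^d$. For real analytic families on $\R$ we determine when it holds, and where such members accumulate: if the family has at least two parameters up to conjugacy and its members do not all have exact overlaps, they accumulate wherever the weak separation property fails. In particular two maps suffice, which answers a question of B\'ar\'any and K\"aenm\"aki. The method also shows that roots of polynomials with coefficients in $\{-1,0,1\}$ are not exponentially separated, which answers a question of Hochman.
\end{abstract}

\section{Introduction}

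An iterated function system (IFS) on $\R^d$ is a collection $\Phi=\{\phi_i\}_{i\in\I}$ of contracting similarities, indexed by a finite set with at least two elements. By Hutchinson's theorem \cite{Hut}, exactly one non-empty compact set $X$ satisfies $X=\bigcup_{i}\phi_i(X)$. This is the self-similar set of $\Phi$. For a word $\ba=a_1\cdots a_n$ write $\phi_{\ba}=\phi_{a_1}\circ\cdots\circ\phi_{a_n}$. The IFS satisfies the \emph{strong separation condition} if the sets $\phi_i(X)$ are disjoint, and it has an \emph{exact overlap} if $\phi_\ba=\phi_\bb$ for two distinct words.

On the line, where $\phi_\ba(x)=r_\ba x+t_\ba$ with $0<|r_\ba|<1$, the ground between these two extremes is measured by
$$\Delta_n^*(\Phi):=\min\{|t_\ba-t_\bb|:\ba,\bb\in\I^n,\ \ba\ne\bb,\ r_\ba=r_\bb\}.$$
One calls $\Phi$ exponentially separated if there is $c>0$ such that $\Delta_n^*(\Phi)\ge c^n$ infinitely often. Hochman \cite{Hoc} proved that in this case $\dim_H X=\min\{1,s\}$, where $\sum_i|r_i|^s=1$, and obtained the corresponding formula for self-similar measures. Shmerkin \cite{Shm} computed the $L^q$ dimensions of these measures under the same hypothesis. The recent preprints \cite{KK,OAI} obtain Hochman's formulas assuming only that there are no exact overlaps.

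Hochman asked in \cite{HocICM} whether an IFS without exact overlaps must be exponentially separated. Baker \cite{Bak1} and B\'ar\'any and K\"aenm\"aki \cite{BK} independently showed that, on the contrary, $\Delta_n^*$ can decay at any prescribed speed. Baker's examples have a rational contraction ratio and at least six maps, and Chen \cite{Chen} adapted them to algebraic ratios and four maps. The examples in \cite{BK} have the form $\{\lambda x,\lambda x+t,\lambda x+1\}$, and that paper leaves open whether two maps can be enough. Baker \cite{Bak2} then gave a sufficient condition for a parameterised family to contain such examples. It requires the parameter space to be a product, each factor to control a subsystem with exact overlaps of its own, and these overlaps to satisfy some topological hypotheses. Varj\'u \cite[Section 4]{Var} explained heuristically why examples should be expected in general two-parameter families, and noted that the missing step is to show that curves of exact overlaps cross one another.

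This paper has two main results. Theorem \ref{general} gives a necessary and sufficient condition for the conclusion of Baker's theorem, valid for all continuous families on $\R^d$. Theorem \ref{analytic} decides this condition for analytic families on $\R$, without any product structure or transversality assumption, and locates the parameters in question. One consequence is a dichotomy. An IFS on $\R$ whose self-similar set is not a point either satisfies the strong separation condition, or is a limit of systems with the same number of maps, no exact overlaps, and $\Delta_n^*$ decaying as fast as we please. This includes systems of two maps.

The crossings come from a simple cancellation identity (Lemma \ref{cancel}). In the last section we apply the same identity to the polynomials that govern Bernoulli convolutions, and answer \cite[Question 1.10]{Hoc} in the negative. We do not settle whether a Bernoulli convolution without exact overlaps can fail to be exponentially separated.

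\section{Preliminaries and main results}

For similarities $\phi(x)=rOx+t$ and $\phi'(x)=r'O'x+t'$ of $\R^d$, with $r,r'>0$ and $O,O'$ orthogonal, put
$$\dist(\phi,\phi'):=|t-t'|+|\log r-\log r'|+\|O-O'\|.$$
This is the distance used in \cite{Bak2,HocRd}. A \emph{continuous family} consists of a locally compact separable metric space $U$ and systems $\Phi_u=\{\phi_{i,u}\}_{i\in\I}$ on $\R^d$ that depend continuously on $u\in U$. The functions
$$\Delta_n(u):=\min\{\dist(\phi_{\ba,u},\phi_{\bb,u}):\ba,\bb\in\I^n,\ \ba\neq\bb\}$$
are continuous, and their zero sets $H(n)$ form an increasing sequence of closed sets. The union $H:=\bigcup_nH(n)$ is the set of parameters with an exact overlap, because an overlap between $\ba$ and $\bb$ gives one between $\ba\bb$ and $\bb\ba$. A \emph{rate} is any sequence $\omega=(\omega_n)$ of positive numbers. We are interested in the sets
$$E(\omega):=\{u\in U\setminus H:\Delta_n(u)\le\omega_n\text{ for all sufficiently large }n\}.$$
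On the line, all of our results also hold with $\Delta_n^*$ in place of $\Delta_n$; see Remark \ref{strict}.

Call $W\subseteq H$ \emph{levelwise open} if $W\cap H(n)$ is relatively open in $H(n)$ for every $n$. Call $S\subseteq H$ \emph{escaping} if, whenever a levelwise open set $W$ meets $S$, the intersection $W\cap S$ is not contained in any $H(n)$.

\begin{thm}\label{general}
For a continuous family of IFSs on $\R^d$ the following are equivalent.
\begin{enumerate}
\item $E(\omega)\ne\emptyset$ for every rate $\omega$.
\item There is a non-empty escaping set.
\end{enumerate}
Moreover, an open set that meets an escaping set contains uncountably many points of $E(\omega)$, for every rate $\omega$.
\end{thm}

Remark \ref{recover} deduces the main theorem of \cite{Bak2} from this.

By an \emph{analytic family} we mean a family $\phi_{i,u}(x)=r_i(u)x+t_i(u)$ on $\R$, where $U\subseteq\R^k$ is open and connected, the functions $r_i,t_i$ are real analytic, and $0<|r_i|<1$. To exclude trivial cases we always assume that \emph{$H\neq U$, and that no $\Phi_u$ has a single point as its self-similar set}. We regard $r_\ba$, $t_\ba$ and the fixed point $x_\ba=t_\ba/(1-r_\ba)$ as functions on $U$. For $\bi\in\I^\N$ let $\pi_\bi:=\lim_n x_{i_1\cdots i_n}$ be the point coded by $\bi$.

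Fix two letters $1,2\in\I$ and let $U':=\{x_1\ne x_2\}$. Maps with a common fixed point commute, so $U'\supseteq U\setminus H$. On $U'$ define
$$M:=\big((r_i)_{i\in\I},(\xi_i)_{i\in\I}\big),\qquad \xi_i:=\frac{x_i-x_1}{x_2-x_1}.$$
Then $M(u)=M(v)$ precisely when an affine map conjugates $\phi_{i,u}$ to $\phi_{i,v}$ for all $i$. The \emph{rank} of the family is the largest rank of the derivative $DM$. It counts the parameters that cannot be removed by a change of coordinates on $\R$.

Recall that an IFS has the \emph{weak separation property} if the identity is not a limit of maps $\phi_\ba^{-1}\circ\phi_\bb\neq\id$ (see \cite{BG,Zer}).

\begin{thm}\label{analytic}
Let $\{\Phi_u\}_{u\in U}$ be an analytic family.
\begin{enumerate}
\item If the rank is at least two, then the following are equivalent for each $u\in U$.
\begin{itemize}
\item[(a)] For every rate $\omega$, every neighbourhood of $u$ contains uncountably many points of $E(\omega)$.
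\item[(b)] Every neighbourhood of $u$ contains a parameter at which the weak separation property fails.
\item[(c)] On every neighbourhood of $u$, some difference $\pi_\bi-\pi_\bj$ takes both positive and negative values.
\end{itemize}
\item If the rank is at most one, then $E(\omega)=\emptyset$ for some rate $\omega$.
\end{enumerate}
\end{thm}

Thus, in rank at least two, it is enough that a single pair of points of the self-similar set exchange their order. Often there is nothing at all to check.

\begin{cor}\label{super}
In an analytic family of rank at least two, every $E(\omega)$ is dense in the open set $\{u:\sum_i|r_i(u)|>1\}$.
\end{cor}

\subsection{Proof of Theorem \ref{general}}

The proof of sufficiency is a form of Khintchine's construction of singular vectors \cite{Khi}, for which an abstract framework is given in \cite{KMWW}. The same idea underlies the constructions in \cite{Bak2,BK} and the heuristic in \cite{Var}. Necessity is proved by a diagonal argument.

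\begin{proof}[Proof of Theorem \ref{general}]
\textbf{Sufficiency.} Let $S$ be escaping, let $V$ be an open set containing a point $u\in S\cap H(n_0)$, and let $\omega$ be a rate. Choose an open set $V'\ni u$ with compact closure in $V$, and put
$$W:=\{v\in H\cap V':\Delta_n(v)<\omega_n\text{ for all }n\ge n_0\}.$$
On $H(m)$ the inequalities with $n\geq m$ hold automatically, so $W$ is levelwise open and contains $u$. Let $Y$ be the closure of $W\cap S$. It is a non-empty compact subset of $V$, and $Y\setminus H\subseteq E(\omega)$ by continuity.

If an open set $B$ meets $Y$, then $B\cap W$ is levelwise open and meets $S$. Hence $B\cap W\cap S$ lies in no $H(n)$, and in particular it is infinite. So $Y$ has no isolated points and each $Y\cap H(n)$ is nowhere dense in $Y$. By Baire's theorem $Y\setminus H$ is uncountable.

\medskip\noindent\textbf{Necessity.} Assume that every $E(\omega)$ is non-empty. Call $A\subseteq U$ \emph{$N$-rich} if for every rate $\omega$ there is $v\in A\setminus H$ with $\Delta_n(v)\le\omega_n$ for all $n\ge N$. If $A$ is not $N$-rich, we call a rate for which this fails a witness. Let $S_N$ be the set of points all of whose neighbourhoods are $N$-rich. Then $S_N\subseteq S_{N+1}$, and $S_N\subseteq H(N)$ because $\Delta_N$ is continuous. A finite union of sets that are not $N$-rich is not $N$-rich, as one sees by taking the minimum of their witnesses. Therefore
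\begin{equation}\label{rich}
\text{every compact $N$-rich set meets $S_N$.}
\end{equation}
We show that $S:=\bigcup_NS_N$ is non-empty and escaping.

Write $U$ as an increasing union of compact sets $A_N$. If $S$ were empty, then by \eqref{rich} there would be a witness $\omega^{(N)}$ that $A_N$ is not $N$-rich, for every $N$. Put $\omega_n:=\min_{N\le n}\omega_n^{(N)}$. For large $N$, a given point of $E(\omega)$ lies in $A_N$ and satisfies $\Delta_n\le\omega_n^{(N)}$ for all $n\ge N$. This is a contradiction, so $S\neq\emptyset$.

Now suppose that $W$ is levelwise open, $u\in W\cap S$, and $W\cap S\subseteq H(N)$. Increasing $N$, we may assume that $u\in S_N$. Choose a compact neighbourhood $K$ of $u$ with $K\cap H(N)\subseteq W$. For $m\ge N$ the set $(K\cap H(m))\setminus W$ is compact and disjoint from $H(N)$, so on it $\Delta_N>\delta_m$ for some $\delta_m>0$. We may assume that $\delta_m$ decreases to zero. Let
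$$K_m:=\{v\in K:\delta_{m+1}\le\Delta_N(v)\le\delta_m\}.$$
A point of $K_m\cap S_m$ would belong to $W$ by the choice of $\delta_m$. It would then belong to $H(N)$, contrary to $\Delta_N\geq\delta_{m+1}$. So by \eqref{rich} there is a witness $\omega^{(m)}$ that $K_m$ is not $m$-rich.

Since $K$ is $N$-rich, some $v\in K\setminus H$ satisfies
$$\Delta_n(v)\le\min\{\delta_N,\omega_n^{(N)},\ldots,\omega_n^{(n)}\}\quad\text{for all }n\ge N.$$
As $0<\Delta_N(v)\le\delta_N$, the point $v$ lies in $K_m$ for some $m\ge N$. But $\Delta_n(v)\le\omega_n^{(m)}$ for all $n\ge m$, which contradicts the choice of $\omega^{(m)}$.
\end{proof}

\begin{remark}\label{recover}
In \cite[Theorem 2.1]{Bak2} the parameter space is a product $U_1\times U_2$. One subsystem depends only on the first coordinate and another only on the second. Let $H_1=\bigcup_n H_1(n)$ and $H_2=\bigcup_n H_2(n)$ be their sets of exact overlaps. The hypotheses there imply that $H_1$ and $H_2$ are non-empty and have the following property. If $u\in H_1(n)$ and $v\in H_2(n)$, then there are $u_1\in H_1$ arbitrarily near $u$, for each of which there are $v_1\in H_2$ arbitrarily near $v$ with $(u_1,v_1)\notin H(n)$.

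This makes $H_1\times H_2$ escaping. Indeed, let $W$ be a levelwise open set containing $(u,v)\in H_1\times H_2$, and let $n$ be large. Since $U_1\times\{v\}\subseteq H(n)$, we can choose $u_1$ as above with $(u_1,v)\in W$. Since $\{u_1\}\times U_2$ lies in some $H(n_1)$, we can then choose $v_1$ with $(u_1,v_1)\in W\setminus H(n)$.
\end{remark}

\subsection{Proof of Theorem \ref{analytic}}

Fix an analytic family. Let $\F$ be the set of functions $t_\ba-t_\bb$ for which $\bb$ is a rearrangement of $\ba$, and let $\G$ be the set of finite sums of elements of $\F$. Put $\rho:=\prod_ir_i^2$. As $0<\rho<1$, its powers tend to zero in $C^1$ on compact sets. We write $Z(f)$ for the zero set of $f$. A zero of a map into $\R$ or $\R^2$ is \emph{regular} if the derivative there is surjective. We begin with some elementary observations.

\begin{lemma}\label{basic}
\begin{enumerate}
\item Each $H(n)$ is the zero set of a non-zero analytic function. If $f\in\F$ is not identically zero, then $Z(f)\subseteq H(n)$ for some $n$.
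\item There is a non-zero analytic function $G_0$ on $U$ such that, wherever $G_0\ne0$, the map $M$ is defined and $DM$ has its largest rank.
\item For all words $\ba,\bb$, the function $e_{\ba,\bb}:=(1-r_\ba)(1-r_\bb)(x_\ba-x_\bb)$ is in $\F$. At each parameter, some $e_{i,j}$ with $i,j\in\I$ is non-zero.
\item $\G$ is closed under multiplication by integer polynomials in the $r_i$.
\item For each finite $\F_0\subset\F$ there is $D\in\N$ with the following property. If $f_1,\ldots,f_l\in\F_0$, and $n_1,\ldots,n_l\geq0$ are integers any two of which differ by at least $D$, then $\sum_j\rho^{n_j}f_j\in\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1, take the product of $(r_\ba-r_\bb)^2+(t_\ba-t_\bb)^2$ over distinct $\ba,\bb\in\I^n$, and note that rearranging a word does not alter its ratio. For 2, multiply a suitable minor of $DM$ by a high power of $x_2-x_1$. For 3, a calculation gives $e_{\ba,\bb}=t_{\ba\bb}-t_{\bb\ba}$, and by assumption the fixed points $x_i$ never all coincide.

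When $\bb$ is a rearrangement of $\ba$ we have
\begin{equation}\label{concat}
t_{\ba\ba'}-t_{\bb\bb'}=(t_\ba-t_\bb)+r_\ba(t_{\ba'}-t_{\bb'}).
\end{equation}
Thus $r_i\F\subseteq\F$, and as $-\F=\F$ this gives 4. Also, appending a common suffix does not change $t_\ba-t_\bb$. So for large $D$ each $f_j\in\F_0$ equals $t_{\ba_j}-t_{\bb_j}$ for two words containing every letter exactly $2D$ times. Let $\bp$ contain every letter exactly twice, and order the terms so that $n_1<\cdots<n_l$. By \eqref{concat}, the sum in 5 is produced by the word $\bp^{n_1}\ba_1\bp^{n_2-n_1-D}\ba_2\cdots\ba_l$ and the corresponding word built from the $\bb_j$.
\end{proof}

Call $u\in U$ a \emph{crossing} if it is a regular zero of $(f,g)$ for some $f,g\in\F$. To prove that (c) implies (a) we show that the crossings form an escaping set, so that it suffices to find one of them. A change of sign provides a hypersurface $Z(f)$ with $f\in\F$. It is easy to cut this hypersurface transversally by the zero set of some $g\in\G$, but zeros of elements of $\G$ need not cause exact overlaps. The next lemma repairs this: after a small perturbation of $f$, the same intersection is cut out by an element of $\F$.

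\begin{lemma}\label{cancel}
Let $f\in\F$ and $g\in\G$. There are analytic functions $\tilde g,h$ and an integer $\beta$ such that, for every $N\ge\beta$, both
$$f_N:=f+\rho^N\tilde g\qquad\text{and}\qquad g_N:=hf_N-\rho^{N+\beta}g$$
belong to $\F$.
\end{lemma}

\begin{proof}
Write $g=\gamma_1+\cdots+\gamma_L$ with $\gamma_j\in\F$, and let $D$ be given by Lemma \ref{basic}.5 for $\{f,\gamma_1,\ldots,\gamma_L\}$. Put
\begin{equation}\label{sidon}
\beta_j:=D(j+2Lj^2)\quad(1\le j\le L),\qquad\beta:=\beta_L.
\end{equation}
These numbers form a Sidon set: the differences $\beta_i-\beta_j$ with $i\ne j$ are distinct multiples of $D$. Indeed, the integer $(i-j)(1+2L(i+j))$ determines $i-j$ by reduction modulo $2L$, and then determines $i+j$. Define
$$\tilde g:=\sum_i\rho^{\beta_i}\gamma_i,\qquad h:=\sum_j\rho^{\beta-\beta_j}.$$
In the product $h\tilde g$ the terms with $i=j$ add up to $\rho^\beta g$. Hence
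\begin{equation}\label{identity}
g_N=\sum_j\rho^{\beta-\beta_j}f+\sum_{i\ne j}\rho^{N+\beta+\beta_i-\beta_j}\gamma_i.
\end{equation}
For $N\ge\beta$, any two of the exponents in \eqref{identity} differ by at least $D$. The same is true of the exponents $0,N+\beta_1,\ldots,N+\beta_L$ in $f_N$. Now apply Lemma \ref{basic}.5.
\end{proof}

\begin{lemma}\label{escape}
The set of crossings is escaping.
\end{lemma}

\begin{proof}
Crossings belong to $H$ by Lemma \ref{basic}.1. Let $u$ be a regular zero of $(f,g)$ with $f,g\in\F$, let $W\ni u$ be levelwise open, and let $n\in\N$. Write $H(n)=Z(G)$ with $G$ analytic and non-zero. We must find a crossing in $W\setminus Z(G)$.

Choose $e\in\F$ with $e(u)\ne0$. The functions $s=f/e$ and $z=g/e$ extend to analytic coordinates $(s,z,y)$ centred at $u$, with $y$ absent if $k=2$. We work in a small closed cube of half-width $\eta$ in these coordinates. Since $Z(f)$ lies in some $H(n')$, we may assume that all points of the cube with $s=0$ belong to $W$. Fix $s_0$ and $y$ such that $G(s_0,\cdot\,,y)$ is not identically zero.

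Let $j$ be so large that $g-\rho^je\in\F$, and that $\rho^l<\eta$ and $\|\nabla\rho^l\|<1/2$ on the cube for all $l\ge j$. For each $s$ the equation $z=\rho(s,z,y)^j$ has a unique solution $z=\zeta_j(s)\in(0,\eta)$, and $\zeta_j$ is analytic. As $\zeta_j(s_0)\to0$, we can fix $j$ with $G(s_0,\zeta_j(s_0),y)\neq0$. Then $G$ has only isolated zeros on the arc
$$C:=\{(s,\zeta_j(s),y):|s|\le\eta\}.$$
This arc lies in $Z(g-\rho^je)$, hence in some $H(n'')$, and its point with $s=0$ is in $W$. So for some $\eta'>0$ all points of $C$ with $0<s\le\eta'$ belong to $W\setminus Z(G)$.

For large $l$ we have $f-\rho^le\in\F$, and along $C$ the function $s-\rho^l$ is negative at $s=0$ and positive at $s=\eta'$. It therefore vanishes at a point of $C\cap W\setminus Z(G)$. This point is a zero of
$$(f-\rho^le,\ g-\rho^je)=e\cdot(s-\rho^l,\ z-\rho^j),$$
and it is regular by the bound on the gradients.
\end{proof}

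\begin{lemma}\label{cross}
Suppose that the rank is at least two and that $u$ satisfies (c). Then every neighbourhood of $u$ contains a crossing.
\end{lemma}

\begin{proof}
Let $B$ be an open ball about $u$, small enough that some $e\in\F$ has no zero in $B$.

\medskip\noindent\textbf{Finding a regular hypersurface.} By (c), some $x_\ba-x_\bb$ takes both signs on $B$, and hence so does $f_0:=e_{\ba,\bb}\in\F$. Choose affine coordinates $(s,y)$ and a cylinder $[s_-,s_+]\times Y\subset B$, with $Y$ open, such that $f_0(s_-,y)<0<f_0(s_+,y)$ for all $y\in Y$. Each function $f_0(\cdot\,,y)$ has a zero of odd order in $(s_-,s_+)$. Let $m$ be the least odd order that occurs, say at $(s_0,y_0)$.

Pass to a smaller cylinder about $(s_0,y_0)$ on which $\partial_s^mf_0\ne0$, and on whose two ends $f_0$ still has opposite signs. There each $f_0(\cdot\,,y)$ has a zero of order at least $m$. By Rolle's theorem it has at most $m$ zeros counted with multiplicity. So it has a single zero $\sigma(y)$, of order exactly $m$. The implicit function theorem, applied to $\partial_s^{m-1}f_0$, shows that $\sigma$ is analytic. Thus $f_0$ is the product of $(s-\sigma(y))^m$ and a non-vanishing analytic function. Since $m$ is odd, we can write $f_0/e=\tau^m$, where $(\tau,y)$ are analytic coordinates near $(s_0,y_0)$.

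Fix $y$ so that the function $G_0$ of Lemma \ref{basic}.2 is not identically zero in $\tau$. Choose $\eta>0$ so that $G_0\ne0$ for $0<\tau\le\eta$. For large $n$ the function $\tau-\rho^{n/m}$ vanishes at some point $u_0$ of this segment, and its $\tau$-derivative there is positive. Now $\tau^m-\rho^n$ is the product of $\tau-\rho^{n/m}$ and a function that is positive at $u_0$. So $u_0\in B$ is a regular zero of
$$f:=f_0-\rho^ne=e(\tau^m-\rho^n),$$
and $DM(u_0)$ has rank at least two. For large $n$ we have $f\in\F$ by Lemma \ref{basic}.5.

\medskip\noindent\textbf{Cutting it transversally.} Some coordinate $\xi$ of $M$ has differential at $u_0$ independent of that of $f$. Then $(f,\xi)$ is a submersion near $u_0$, so $(f,q\xi-p)$ has a regular zero $u_1\in B\cap U'$ for a suitable rational $p/q$. Put
$$g:=\begin{cases}(qr_i-p)e_{2,1}&\text{if }\xi=r_i,\\ q(1-r_2)e_{i,1}-p(1-r_i)e_{2,1}=(q\xi_i-p)(1-r_i)e_{2,1}&\text{if }\xi=\xi_i.\end{cases}$$
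Then $g\in\G$ by Lemma \ref{basic}.4, and $u_1$ is a regular zero of $(f,g)$.

Let $f_N,g_N\in\F$ be given by Lemma \ref{cancel}. Since $f_N\to f$ in $C^1$ near $u_1$, the map $(f_N,g)$ has a regular zero in $B$ for large $N$. At that point $g_N=0$ and $\nabla g_N=h\nabla f_N-\rho^{N+\beta}\nabla g$. So it is also a regular zero of $(f_N,g_N)$.
\end{proof}

The implication from (b) to (c) is a rigidity statement. Its proof magnifies and composes maps close to the identity, a device used by Fraser, Henderson, Olson and Robinson \cite{FHOR} to study Assouad dimension. For a related rigidity theorem, concerning systems whose self-similar set is an interval, see Tetenov \cite{Tet}.

\begin{lemma}\label{rigid}
Suppose that $\Phi_u$ fails the weak separation property, and that on some neighbourhood of $u$ no difference $\pi_\bi-\pi_\bj$ takes both signs. Then $\Phi_v$ is affinely conjugate to $\Phi_u$ for all $v$ near $u$.
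\end{lemma}

\begin{proof}
The self-similar set of $\Phi_u$ is infinite, and the fixed points of words that contain every letter and have positive ratio are dense in it. Choose two such words $\bc,\bc_1$ whose fixed points at $u$ are distinct and lie strictly between two points $\pi_{\bi^-}(u)<\pi_{\bi^+}(u)$. Fix $v$ in the given neighbourhood, so near $u$ that these four points keep their strict order.

Let $\Pi:=\{(\pi_\bi(u),\pi_\bi(v)):\bi\in\I^\N\}$. Let $\Gamma$ be the closure, in the space of pairs of affine maps, of the set of all pairs $(\phi_{\ba,u}^{-1}\phi_{\bb,u},\ \phi_{\ba,v}^{-1}\phi_{\bb,v})$. We have $\phi_\ba^{-1}\phi_\bb(x)-y=(\phi_\bb(x)-\phi_\ba(y))/r_\ba$, and $r_\ba$ has constant sign. So the hypothesis gives
\begin{equation}\label{order}
(\psi(x)-y)(\psi'(x')-y')\ge0\quad\text{for }(\psi,\psi')\in\Gamma\text{ and }(x,x'),(y,y')\in\Pi.
\end{equation}
Put $(z,z'):=(x_\bc(u),x_\bc(v))$. The sequences $\bc^j\bi^\pm$ code points $(y_j^\pm,w_j^\pm)\in\Pi$ that converge to $(z,z')$ and satisfy $y_j^-<z<y_j^+$ and $w_j^-<z'<w_j^+$. By \eqref{order}, for $(\psi,\psi')\in\Gamma$,
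\begin{equation}\label{trap}
y_j^-<\psi(z)<y_j^+\quad\Longrightarrow\quad w_j^-\le\psi'(z')\le w_j^+.
\end{equation}

\medskip\noindent\textbf{A pair of translations.} Choose words $\ba_n,\bb_n$ whose associated pairs $(\psi_n,\psi_n')\in\Gamma$ satisfy $\id\ne\psi_n\to\id$. By \eqref{trap} we have $\psi_n'(z')\to z'$. The same argument applies to the fixed point of $\bc_1$, so $\psi_n'\to\id$. Each $\psi_n$ moves at least one of our two fixed points. Passing to a subsequence, and exchanging $\bc$ with $\bc_1$ if necessary, we may assume that $\psi_n(z)\ne z$.

Let $\lambda:=r_\bc(u)$ and fix $\eta>0$ with $[z-\eta,z+\eta]\subset(y_0^-,y_0^+)$. Choose integers $l_n\to\infty$ with $\lambda\eta<\lambda^{-l_n}|\psi_n(z)-z|\le\eta$. Let $(\chi_n,\chi_n')\in\Gamma$ be the pair associated to the words $\ba_n\bc^{l_n}$ and $\bb_n\bc^{l_n}$. The slopes of both maps tend to $1$, we have $\lambda\eta<|\chi_n(z)-z|\le\eta$, and $\chi_n'(z')$ is bounded by \eqref{trap}. So along a subsequence
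$$(\chi_n,\chi_n')\to(T_\alpha,T_{\alpha'}),\qquad\alpha\ne0,$$
where $T_\alpha(x):=x+\alpha$. If $\alpha>0$, then $z+\alpha>y_j^+$ for large $j$, and \eqref{order} gives $z'+\alpha'\ge w_j^+>z'$. The case $\alpha<0$ is symmetric. Hence $\alpha\alpha'>0$.

\medskip\noindent\textbf{A group of translations.} Let $\ba,\bb$ be words and let $\bd$ be a possibly empty word. As $\bc$ contains every letter, there are a word $\bw$ and an integer $j$ such that $\bw\ba\bd$ is a rearrangement of $\bc^j$. The map $\theta:=\phi_\bc^{-j}\phi_{\bw\ba}$ has slope $1/r_\bd$. For $l_n\ge j$ we have, at the parameter $u$,
$$\phi_{\ba_n\bc^{l_n-j}\bw\ba}^{-1}\,\phi_{\bb_n\bc^{l_n-j}\bw\bb}=\theta^{-1}\chi_n\theta\,\phi_\ba^{-1}\phi_\bb\longrightarrow T_{\alpha r_\bd(u)}\,\phi_\ba^{-1}\phi_\bb.$$
The same holds at $v$ with $\chi_n'$ and $\alpha'r_\bd(v)$. Exchanging $\ba_n$ and $\bb_n$ reverses the signs of $\alpha$ and $\alpha'$. Thus $\Gamma$ is invariant under composition on the left with $(T_{\alpha r_\bd(u)},T_{\alpha'r_\bd(v)})$ and with its inverse. Since $(\id,\id)\in\Gamma$, it follows from \eqref{order} that
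\begin{equation}\label{poly}
(x-y+\alpha R(u))(x'-y'+\alpha'R(v))\ge0
\end{equation}
for all $(x,x'),(y,y')\in\Pi$ and every integer polynomial $R$ in the $r_i$.

Taking $(x,x')=(y,y')$ and $R=qr_i-p$ shows that no rational lies strictly between $r_i(u)$ and $r_i(v)$. So $r_i(u)=r_i(v)$ for all $i$. The numbers $R(u)=R(v)$ are dense in $\R$, and therefore \eqref{poly} forces $(x-y)/\alpha=(x'-y')/\alpha'$. Hence one affine map sends each $x_i(u)$ to $x_i(v)$, and this map is the required conjugacy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
\textbf{Rank at least two.} If $v\in E(\omega)$ with $\omega_n=1/n!$, then the words realising $\Delta_n(v)$ give maps $\phi_{\ba,v}^{-1}\phi_{\bb,v}\ne\id$ that tend to the identity. So (a) implies (b). By Lemma \ref{basic}.2, $M$ is not constant on any non-empty open set, so Lemma \ref{rigid} shows that (b) implies (c). Finally, (c) implies (a) by Lemma \ref{cross}, Lemma \ref{escape} and Theorem \ref{general}.

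\medskip\noindent\textbf{Rank at most one.} We claim that for each analytic submanifold $V\subseteq U'$ there are countably many analytic curves $\gamma_j:(0,1)\to U'$, possibly constant, such that the images of the maps $M\circ\gamma_j$ cover $M(V)$. We use induction on $\dim V$, and may assume that $V$ is a coordinate ball. The claim is clear if $M|_V$ is constant. Otherwise some first partial derivative $G$ of a coordinate of $M|_V$ is not identically zero. Where $G\ne0$ the map $M|_V$ has constant rank one, so locally its image is the image of a curve. Each zero of $G$ is a regular zero of $G$ or of one of its iterated partial derivatives. So $Z(G)$ is covered by countably many submanifolds of smaller dimension, and the claim follows.

Apply the claim to $V=U'$. Either $\gamma_j$ takes all its values in $H$, or every $\gamma_j^{-1}(H(n))$ is discrete. In the latter case singletons are levelwise open for the family $\{\Phi_{\gamma_j(s)}\}$, which therefore has no non-empty escaping set. In both cases, using Theorem \ref{general} in the second, there is a rate $\omega^{(j)}$ such that $\gamma_j$ avoids $E(\omega^{(j)})$.

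Conjugation by $x\mapsto\kappa x+c$ turns $rx+t$ into $rx+\kappa t+c(1-r)$. Contractions of $\R$ with signed ratios $r,r'$ satisfy $|r-r'|\le\dist(\phi,\phi')$, so this conjugation multiplies $\Delta_n$ by at most $1+|\kappa|+|c|$. Now put $\omega_n:=n^{-1}\min_{j\le n}\omega_n^{(j)}$. If $u\in E(\omega)$, then $\Phi_u$ is conjugate to some $\Phi_{\gamma_j(s)}$, and it follows that $\gamma_j(s)\in E(\omega^{(j)})$. Hence $E(\omega)=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{super}]
By Lemma \ref{basic}.1 and Baire's theorem, $U\setminus H$ is dense. So it is enough to show that the weak separation property fails at each $u\notin H$ with $\sum_i|r_i(u)|>1$. The words of length $n$ fall into at most $(n+1)^{\#\I}$ rearrangement classes. Hence some class $C$, with common ratio $r$, satisfies
$$|r|\cdot\#C\ge(n+1)^{-\#\I}\Big(\sum_i|r_i(u)|\Big)^n\to\infty.$$
The numbers $t_\ba(u)$ are bounded, so two distinct words in $C$ have $|t_\ba-t_\bb|=O(1/\#C)$. For these words $\phi_\ba^{-1}\phi_\bb$ is a non-trivial translation whose length tends to zero.
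\end{proof}

\begin{remark}\label{strict}
For an IFS on $\R$ we have $\Delta_n\le\Delta_n^*$. In the other direction, the identity $t_{\ba\bb}-t_{\bb\ba}=(t_\ba-t_\bb)(1-r_\bb)+t_\bb(r_\ba-r_\bb)$ gives $\Delta_{2n+1}^*\le\Delta_{2n}^*\le C\Delta_n$, with $C$ independent of $n$. So if $E^*(\omega)$ is defined using $\Delta^*_n$, then
$$E(\omega')\subseteq E^*(\omega)\subseteq E(\omega),\qquad\text{where }\omega_n':=n^{-1}\min\{\omega_{2n},\omega_{2n+1}\}.$$
Our results on the line therefore hold for either notion of distance.
\end{remark}

\section{Examples}

We now apply Theorem \ref{analytic} to systems of two maps, and then to the space of all systems with a given number of maps. We finish with the Bernoulli convolutions, which form a family of rank one. Note that the strong separation condition gives $\Delta_n\ge c^n$ for some $c>0$ and all $n$. So if $\omega_n^{1/n}\to0$, then no parameter in $E(\omega)$ satisfies it. As the condition is open, neither does any parameter in the closure of $E(\omega)$.

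\begin{example}
Let $U=(0,1)^2$ and
$$\Phi_{u,v}:=\{ux,\ vx+1\}.$$
The strong separation condition holds when $u+v<1$, so $H\ne U$. The two fixed points are always distinct and the rank is two. By Corollary \ref{super}, \emph{for every rate with $\omega_n^{1/n}\to0$, the closure of $E(\omega)$ in $U$ is exactly $\{u+v\ge1\}$.} In particular there are systems of two maps, without exact overlaps, for which $\Delta_n^*$ tends to zero as fast as we wish. This answers the question in \cite[Section 2]{BK}. The theorem of \cite{Bak2} cannot produce such a system, since each of its two independent subsystems needs at least two maps.
\end{example}

\begin{example}
\emph{Let $\Phi$ be an IFS of $m\ge2$ maps on $\R$ that fails the strong separation condition and whose self-similar set is not a point. For every rate $\omega$, it is a limit of systems of $m$ maps that have no exact overlaps and satisfy $\Delta_n^*\le\omega_n$ for all large $n$. Furthermore:}
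\begin{enumerate}
\item \emph{If $m\ge3$ and the maps of $\Phi$ have a common ratio, then each approximating system can be chosen to have a common ratio.}
\item \emph{If $m\ge4$ and $\sum_i|r_i|<1$, then the approximating systems can be chosen to have the same ratios as $\Phi$.}
\end{enumerate}

To prove this, we take as parameters the fixed points $(x_1,\ldots,x_m)$, not all equal, together with all the ratios, the common ratio, or no ratio, according to the statement in question. Let $U$ be the connected component containing $\Phi$. The three families have ranks $2m-2$, $m-1$ and $m-2$, so in each case the rank is at least two. For any ratios with $\sum_i|r_i|<1$ we can choose the fixed points so that the maps send $[0,1]$ to disjoint subintervals, in any order. Thus $H\ne U$.

If $\Phi$ has $\sum_i|r_i|\ge1$, then we are in one of the first two families. Here $\Phi$ is a limit of members with $\sum_i|r_i|>1$, and Corollary \ref{super} applies. Otherwise, choose $\bi,\bj$ with $i_1\ne j_1$ such that $\pi_\bi=\pi_\bj$ at $\Phi$. With the ratios held fixed, $\pi_\bi-\pi_\bj$ is a linear form in $(x_1,\ldots,x_m)$. It is not the zero form, because some choice of fixed points gives strong separation. So it takes both signs arbitrarily near $\Phi$, which is condition (c). Remark \ref{strict} completes the proof.

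The lower bounds on $m$ in statements 1 and 2 are sharp. With one map fewer the rank drops to one, and the second part of Theorem \ref{analytic} applies. Statement 1 identifies the closure of the set of examples in the family studied in \cite{BK}. Statement 2 produces examples with four maps for every choice of ratios with $\sum_i|r_i|<1$, whereas those of \cite{Chen} have a common algebraic ratio.
\end{example}

\begin{example}
The systems $\{\lambda x,\lambda x+1\}$ with $\lambda\in(1/2,1)$ generate the Bernoulli convolutions. The rank is one, so arbitrarily fast decay is impossible. Here exact overlaps occur at the roots of non-zero polynomials with coefficients in $\{-1,0,1\}$. By a bound of Mahler \cite{Mah}, two distinct roots of such polynomials of degree at most $n$ are at least $n^{-Cn}$ apart, for an absolute constant $C$. Hochman \cite[Question 1.10]{Hoc} asked whether this can be improved to $c^n$ for some $c>0$. A positive answer would imply exponential separation at every parameter without exact overlaps; see \cite[Section 3]{Var}. The identity \eqref{identity} shows that the answer is negative, and that Mahler's bound is sharp up to the value of $C$.
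\end{example}

\begin{thm}\label{roots}
For every sufficiently large $n$ there are non-zero polynomials $P,Q$ of degree at most $n$ with coefficients in $\{-1,0,1\}$, and numbers $\lambda,\lambda'\in[0.6,0.65]$, such that
$$P(\lambda)=Q(\lambda')=0\qquad\text{and}\qquad0<|\lambda-\lambda'|\le n^{-n/25}.$$
\end{thm}

As in Mignotte's examples of close roots \cite{Mig}, we perturb a fixed polynomial $p$ by terms of high degree. At a root of the perturbed polynomial, $p$ is exponentially small and a high power of $p$ is much smaller still. That power has large coefficients, and the cancellation in Lemma \ref{cancel} removes them.

\begin{proof}[Proof of Theorem \ref{roots}]
Let $p(x):=1-x-x^2$, and put
$$N:=\lfloor n/2\rfloor,\qquad m:=\lfloor(\log N)/5\rfloor,\qquad L:=3^m,\qquad D:=2m+1.$$
Expanding $p^m$ without collecting terms gives $p^m=\gamma_1+\cdots+\gamma_L$, where $\gamma_j=\pm x^{d_j}$ with $0\le d_j<D$. Define $\beta_j$ and $\beta$ by \eqref{sidon}. Since $D\le3^m$, we have $\beta\le3\cdot81^m\le3N^{0.9}$. Let
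$$P:=p+x^N\sum_ix^{\beta_i}\gamma_i,\qquad h:=\sum_jx^{\beta-\beta_j},\qquad Q:=hP-x^{N+\beta}p^m.$$
Exactly as in \eqref{identity},
$$Q=\sum_jx^{\beta-\beta_j}p+\sum_{i\ne j}x^{N+\beta+\beta_i-\beta_j}\gamma_i.$$
Let $n$ be large, so that $N\geq\beta$. In each of the expressions for $P$ and $Q$ as a sum of shifted copies of $p$ and the $\gamma_i$, any two shifts differ by at least $D$, while $p$ and the $\gamma_i$ have degree less than $D$. So both polynomials have coefficients in $\{-1,0,1\}$. Both have constant term $1$ and degree at most $N+2\beta+D\le n$.

On $J:=[0.6,0.65]$ we have $|p|<1$, $p'<-2$ and $h\ge1$, and also $p(0.6)>0>p(0.65)$. Each of $P-p$ and $Q/h-p$ is $x^N$ times a function which, together with its derivative, is bounded on $J$ by a fixed power of $N$. So $P$ and $Q/h$ tend to $p$ in $C^1(J)$. For large $n$ they therefore have zeros $\lambda,\lambda'\in J$ respectively, and $(Q/h)'\le-1$ on $J$.

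The equation $P(\lambda)=0$ reads
$$p(\lambda)=-\lambda^N\sum_i\pm\lambda^{\beta_i+d_i}.$$
The exponents $\beta_i+d_i$ increase by at least $2$ at each step, and $\sum_{l\ge1}\lambda^{2l}<1$. So the first term of the sum outweighs all the others together. It follows that
$$0<|p(\lambda)|\le L\cdot0.65^N\le(2/3)^N$$
for large $n$. Since $Q(\lambda)=-\lambda^{N+\beta}p(\lambda)^m$, the mean value theorem now gives
$$0<|\lambda-\lambda'|\le\frac{|Q(\lambda)|}{h(\lambda)}\le(2/3)^{Nm}.$$
Finally, $Nm\sim(n\log n)/10$ and $\log(3/2)>2/5$, so the right-hand side is at most $n^{-n/25}$ for large $n$.
\end{proof}

\end{document}
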